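\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[a4paper,textwidth=15cm,textheight=24cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{introcor}{Corollary}
\newtheorem{introthm}[introcor]{Theorem}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\calb}{\mathcal{B}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Fibres of word maps on semisimple groups.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
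We study how large a fibre of a non-trivial word map on a semisimple algebraic group can be.
When the Weyl group contains $-1$, we prove that the smallest possible codimension is exactly the rank,
and that the composition of any such word map with the adjoint quotient is equidimensional.
For the other groups, we prove that the codimension is at least half the rank.
These bounds do not depend on the word or on the characteristic.
We also show that, in every type, a generic word in at least three variables takes every regular semisimple value.

The proof sends a fibre to infinity, where the fundamental characters of a word become products of transversality conditions between flags.
A lemma on Schubert varieties shows that sufficiently many of these conditions are independent.
\end{abstract}

Let $G$ be a connected semisimple algebraic group of rank $r$ over an algebraically closed field.
An element $w\neq 1$ of the free group $F_d$ defines by substitution a \emph{word map} $w:G^d\to G$.
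Its fibres occur in several subjects.
The fibre $w^{-1}(1)$ is the representation variety of a one-relator group.
The union of these varieties is the set of tuples which do not freely generate a free group.
Over a finite field, their size measures the probability that random elements satisfy a relation.

The basic result is Borel's theorem that $w$ is dominant \cite{Borel}.
Thus the generic fibre has codimension $\dim G$, and every fibre has codimension at least $1$.
Special fibres may be much larger than the generic one.
For instance, if $m$ is the order of a regular semisimple element, the solutions of $x^m=1$ include a conjugacy class of codimension $r$.
The problem we consider is to determine how small the codimension of a fibre can be when $G$ is fixed and $w$ is arbitrary.

The known improvements of Borel's bound depend on the word.
Larsen and Shalev obtain a codimension of at least $\eps(w)\dim G$ \cite{LS12,LS18}, where $\eps(w)$ cannot be bounded away from $0$ because of the example above.
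For classical groups, Liebeck and Shalev give strong estimates for words which are short compared with the rank \cite{LiSh}.
Products of sufficiently many words in disjoint variables are known to be flat \cite{LST,GH}.
These results do not constrain a single long word on a fixed group, and we know of no published bound better than $1$ which holds for all words, even in $E_8$.

\medskip

Let $T$ be a maximal torus, $W$ the Weyl group, and $\pi:G\to T/W$ the adjoint quotient, which records the conjugacy class of the semisimple part.
For $\SL_n$, this is the characteristic polynomial.
Let $r_0$ be the number of orbits of the opposition involution on the set of simple roots.
One always has $r_0\geq r/2$, and $r_0=r$ if and only if $-1\in W$.
For a simple group, the values are as follows.
$$\begin{array}{c|c|c|c|c}
\text{type} & A_1,\ B_r,\ C_r,\ D_r\ (r\text{ even}),\ E_7,\ E_8,\ F_4,\ G_2 & D_r\ (r\text{ odd}) & E_6 & A_r\\ \hline
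r_0 & r & r-1 & 4 & \lceil r/2\rceil
\end{array}$$

\begin{mainthm}
Let $G$ be a connected semisimple group over an algebraically closed field of any characteristic, and let $w\in F_d\setminus\{1\}$.
Then every fibre of $\pi\circ w:G^d\to T/W$ has codimension at least $r_0$.

If $-1\in W$, then $\pi\circ w$ is onto and all its fibres have pure codimension $r$. If moreover $G$ is simply connected, then $\pi\circ w$ is flat.
\end{mainthm}

This solves the problem when $-1\in W$, and solves it up to a factor $2$ in general.

\begin{introcor}\label{cor_fibres}
For all $w\neq 1$ and all $g\in G$, the fibre $w^{-1}(g)$ has codimension at least $r_0+\dim g^G$, where $g^G$ is the conjugacy class of $g$.

If $-1\in W$, the smallest codimension of a fibre of a non-trivial word map on $G$ is exactly $r$, and every non-empty fibre over a regular element has the expected codimension $\dim G$.
\end{introcor}

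In terms of representation varieties, there is a gap below the dimension attained by free groups.

\begin{introcor}\label{cor_rep}
Let $\Gamma$ be a group generated by $d$ elements which is not free of rank $d$. Then
$$\dim\Hom(\Gamma,G)\leq d\dim G-r_0.$$
If $-1\in W$, this is optimal.
Over $\bbC$, every non-empty closed subvariety of $\Hom(F_d,G)$ of codimension less than $r_0$ contains a faithful representation.
\end{introcor}

\begin{introcor}\label{cor_compact}
Let $G_c$ be a compact connected semisimple Lie group.
The set of tuples in $G_c^d$ which do not freely generate a free group has Hausdorff dimension between $d\dim G_c-r$ and $d\dim G_c-r_0$.
\end{introcor}

Since the bound is uniform in $w$, it also applies when the length of $w$ grows with the size of a finite field.

\begin{introcor}\label{cor_girth}
Fix a simply connected Chevalley group $G$, an integer $d\geq 2$ and $\eps>0$.
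Choose $d$ elements of $G(\bbF_q)/Z(G(\bbF_q))$ uniformly and independently.
With probability tending to $1$ as $q\to\infty$, they satisfy no non-trivial relation of length at most
$(r_0-\eps)\log_{2d-1}q$.
\end{introcor}

This multiplies by $r_0$ the lower bound of Gamburd, Hoory, Shahshahani, Shalev and Vir\'ag for the girth of random Cayley graphs of these groups \cite{GHSSV}.

\medskip

The surjectivity of $\pi\circ w$ implies that every regular semisimple element is a value of $w$.
In characteristic $0$, this part of Main Theorem is known.
It is due to Bandman and Zarhin for $\SL_2$ \cite{BZ}, and to Gordeev, Kunyavski\u\i\ and Plotkin when $-1\in W$ \cite{GKP1}.
They use a subgroup of type $A_1\times\dots\times A_1$ of full rank, an argument which does not bound the size of the fibres.
Such a subgroup does not exist in types $A_r$ ($r\geq2$), $D_{2n+1}$ and $E_6$, where they leave the question open (see also \cite{GKP2}).
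Our method gives an answer in these types under a combinatorial hypothesis on $w$.

\begin{introthm}\label{thm_onto}
Assume that, in some basis of $F_d$, the cyclic reduction of $w$ has a cyclic subword $ab$ of length two such that $b^{-1}a^{-1}$ is not a cyclic subword.
Then $\pi\circ w$ is onto for every connected semisimple group $G$.

For $d\geq 3$, the proportion of cyclically reduced words of length $L$ satisfying this hypothesis tends to $1$ as $L\to\infty$.
\end{introthm}

When $-1\notin W$, our results are therefore partial. We do not know whether $r_0$ can be replaced by $r$ in Main Theorem, nor whether the hypothesis of Theorem \ref{thm_onto} can be removed.

\medskip

To bound the dimension of a subvariety of $G^d$, we bound the dimension of its cone at infinity.
For a suitable choice of weights, the cone at infinity of $G$ consists of elements which have rank at most one in every fundamental representation.
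This is the horospherical contraction of Popov and Vinberg \cite{Popov,Vinberg}, which Manon has applied to character varieties of free groups \cite{Manon1,Manon2}.
At a point of this cone, each generator has an attracting flag and a repelling flag, and the leading term of a fundamental character of $w$ is a product with one factor for each pair of consecutive letters.
This computation is the algebraic form of ping-pong \cite{Tits}. For $\SL_2$, it is close to the relation between traces and translation lengths on trees \cite{MS}. See \cite{BJ} for a recent use of rank one limits to show that words do not vanish identically.

The main point is to count how many conditions on the flags are needed to kill all these leading terms.
The same $2d$ flags occur in all the factors, so the conditions could a priori be redundant.
The Independence Lemma (Lemma \ref{lem_indep}) shows that they are not, as long as they come from distinct fundamental representations, no two of which are dual to each other.

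Section \ref{sec_prelim} fixes notation.
Section \ref{sec_indep} proves the Independence Lemma.
Section \ref{sec_infinity} describes the cone at infinity and the leading terms.
Main Theorem and the corollaries are proved in Section \ref{sec_proof}, and Theorem \ref{thm_onto} in Section \ref{sec_onto}.
Section \ref{sec_examples} gives examples and shows where the method stops.

\section{Preliminaries}\label{sec_prelim}

\subsection{Basic vocabulary}\label{sec_vocab}

We work over an algebraically closed field $k$, and identify varieties with their sets of $k$-points.
A closed subset has codimension at least $c$ if all its irreducible components do. This includes the empty set.
We put $N=d\dim G$.

Fix a Borel subgroup $B\supset T$.
The simple roots $\alpha_i$, the simple coroots $\alpha_i^\vee$, the simple reflections $s_i$ and the fundamental weights $\omega_i$ are indexed by $\Delta=\{1,\dots,r\}$.
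Let $\sigma_0$ be the longest element of $W$, or a representative of it in $G$.
The \emph{opposition involution} $i\mapsto i^*$ is defined by $\omega_{i^*}=-\sigma_0\omega_i$.

Let $\tilde G\to G$ be the simply connected cover.
The induced maps $\tilde G^d\to G^d$ and $\tilde T/W\to T/W$ are finite and onto, and they intertwine the maps $\pi\circ w$ of $\tilde G$ and of $G$.
So the preimage in $\tilde G^d$ of a fibre for $G$ is a finite union of fibres for $\tilde G$, and surjectivity for $\tilde G$ implies surjectivity for $G$.
It is therefore enough to prove Main Theorem and Theorem \ref{thm_onto} for $\tilde G$.
\emph{Except in the proofs of the corollaries, we assume that $G$ is simply connected.}

\subsection{Fundamental representations and flags}

Let $\rho_i:G\to\SL(V_i)$ be the irreducible representation with highest weight $\omega_i$, and let $\chi_i$ be its character.
By a theorem of Steinberg \cite[\S6]{Steinberg}, valid in any characteristic, $T/W\simeq\bbA^r$ and
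$$\pi=(\chi_1,\dots,\chi_r).$$

The dual of $V_i$ is $V_{i^*}$.
For each $i$, we fix a non-degenerate invariant pairing $(\,\cdot\,,\cdot\,):V_{i^*}\times V_i\to k$.
By Schur's Lemma, the pairings chosen for $i$ and for $i^*$ agree up to the order of the arguments and a non-zero scalar.
For $X\in\End(V_{i^*})$, define $X^\dagger\in\End(V_i)$ by $(Xu,v)=(u,X^\dagger v)$. Then
\begin{equation}\label{eq_dagger}
\rho_i(g^{-1})=\rho_{i^*}(g)^\dagger .
\end{equation}

Let $L_i\subset V_i$ be the highest weight line.
Its stabilizer is the parabolic subgroup generated by $B$ and the reflections $s_j$ with $j\neq i$.
Every weight of $V_i$ other than $\omega_i$ is obtained from $\omega_i-\alpha_i$ by subtracting a (possibly empty) sum of simple roots.

A \emph{flag} is a point of $\calb=G/B$. Note that $\dim G=2\dim\calb+r$.
A flag $\xi=gB$ defines lines $\xi_i=gL_i\subset V_i$, and it is determined by these $r$ lines.

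\begin{dfn}
For $i\in\Delta$, let $D_i=\{(\xi,\eta)\in\calb^2\mid (\xi_{i^*},\eta_i)=0\}$.
\end{dfn}

Two weight spaces pair non-trivially exactly when their weights are opposite.
Thus $(L_{i^*},\sigma_0L_i)\neq0$ and $(L_{i^*},L_i)=0$.
It follows that $D_i$ is a proper closed subset of $\calb^2$ which contains the diagonal.
For $\SL_n$, the condition defining $D_i$ says that the subspace of dimension $n-i$ of $\xi$ is not transverse to the subspace of dimension $i$ of $\eta$.

\subsection{Turns}

Let $x_1,\dots,x_d$ be a basis of $F_d$, and let $A=\{x_1^{\pm1},\dots,x_d^{\pm1}\}$ be the set of \emph{letters}.
Conjugating $w$ does not change $\pi\circ w$, and changing the basis precomposes it with an automorphism of the variety $G^d$.
So we are free to choose the basis, and we always assume that
$$w=a_1a_2\cdots a_\ell,\qquad a_m\in A,\quad \ell\geq1,$$
is cyclically reduced.

\begin{dfn}
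A \emph{turn} of $w$ is a pair of letters $(a,b)$ of the form $(a_m,a_{m+1})$, where indices are taken modulo $\ell$.
It is \emph{unmatched} if $(b^{-1},a^{-1})$ is not a turn of $w$.
\end{dfn}

If $(a,b)$ is a turn, the letters $a^{-1}$ and $b$ are distinct.

\section{The Independence Lemma}\label{sec_indep}

A point of $\calb^A$ is a family of flags $\xi=(\xi^a)_{a\in A}$.
The condition $(\xi^a,\xi^b)\in D_i$ involves only the two lines $\xi^a_{i^*}$ and $\xi^b_i$.
The next lemma says that conditions which have no line in common are independent, even if they have flags in common.

\begin{lem}[Independence Lemma]\label{lem_indep}
Let $S\subset\Delta$, and for each $i\in S$ let $b_i,b_i'\in A$ be two distinct letters.
Assume that the subsets
$$\{(b_i,i^*),\,(b'_i,i)\}\subset A\times\Delta,\qquad i\in S,$$
are pairwise disjoint.
Then the set
$$Y=\{\xi\in\calb^A\mid (\xi^{b_i},\xi^{b'_i})\in D_i\text{ for all }i\in S\}$$
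has codimension at least $\#S$ in $\calb^A$.
\end{lem}

\begin{proof}
We view $\calb^A$ as the flag variety of the group $G^A$, whose simple reflections are indexed by $A\times\Delta$.
Let $Y'$ be an irreducible component of $Y$, and let $c$ be its codimension.

We first find a Schubert variety of dimension $c$ all of whose translates meet $Y'$.
Let $h$ be an ample divisor class. The class $h^{\dim Y'}$ has dimension $c$, and its intersection number with $Y'$ is positive.
Since the Bruhat decomposition is cellular, this class is a linear combination of classes of Schubert varieties of dimension $c$ (\cite[Example 1.9.1]{Fulton}).
So there exists $\sigma\in W^A$ of length $c$ whose Schubert variety $\Sigma$ has non-zero intersection number with $Y'$.
As $G^A$ is connected, every translate of $\Sigma$ has the same intersection number with $Y'$, and therefore meets $Y'$.

Now assume that $c<\#S$.
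A reduced expression of $\sigma$ involves at most $c$ elements of $A\times\Delta$.
By the disjointness hypothesis, there is some $i\in S$ such that it involves neither $(b_i,i^*)$ nor $(b'_i,i)$.
Then $\Sigma$ lies in the orbit of the base point under a standard parabolic subgroup of $G^A$ which preserves $L_{i^*}$ in the factor $b_i$, and $L_i$ in the factor $b_i'$.
In other words,
$$\xi^{b_i}_{i^*}=L_{i^*}\quad\text{and}\quad \xi^{b'_i}_i=L_i\qquad\text{for all }\xi\in\Sigma.$$
Translate $\Sigma$ by $\sigma_0$ in the factor $b'_i$, and by the identity in the other factors.
Since $b_i\neq b'_i$, the two lines become $L_{i^*}$ and $\sigma_0L_i$, which pair non-trivially.
So this translate is disjoint from $Y$, a contradiction.
\end{proof}

\section{Going to infinity}\label{sec_infinity}

\subsection{The cone at infinity}

Let $\delta$ be the sum of the positive coroots, so that $\langle\alpha_i,\delta\rangle=2$ for all $i$.
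The integers $n_i=\langle\omega_i,\delta\rangle$ are positive and satisfy $n_{i^*}=n_i$.
Consider the vector space
$$E=\bigoplus_{i\in\Delta}\End(V_i),$$
and for $t\in k$ and $X=(X_i)\in E$, put $t\cdot X=(t^{n_i}X_i)$.

The homomorphism $\rho=(\rho_1,\dots,\rho_r)$ is injective on $T$ because the $\omega_i$ generate its character group.
Since a non-trivial closed normal subgroup of $G$ meets $T$ non-trivially, $\rho$ is injective.
Its image is a closed subgroup of $\prod\SL(V_i)$, so it is closed in $E$.
For $g=(g_1,\dots,g_d)\in G^d$, we write $t\cdot\rho(g)=(t\cdot\rho(g_1),\dots,t\cdot\rho(g_d))\in E^d$.

\begin{dfn}
Let $Z\subset G^d$ be closed and irreducible.
We denote by $\hat Z$ the closure in $E^d\times\bbA^1$ of
$$\{(t\cdot\rho(g),t)\mid g\in Z,\ t\in k^*\}.$$
The \emph{cone at infinity} of $Z$ is $Z_\infty=\{X\in E^d\mid (X,0)\in\hat Z\}$.
\end{dfn}

\begin{lem}\label{lem_dim}
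One has $\dim Z_\infty=\dim Z$.
\end{lem}

\begin{proof}
The variety $\hat Z$ is irreducible of dimension $\dim Z+1$, and the function $t$ is not identically zero on it.
Fixing $g$ and letting $t$ go to $0$, we see that $0\in Z_\infty$.
So $Z_\infty$ is a non-empty hypersurface of $\hat Z$, and Krull's principal ideal theorem applies.
\end{proof}

Given two flags $\xi,\eta$, let $E_i(\xi,\eta)\subset\End(V_i)$ be the line consisting of the maps
$$y\mapsto (u,y)\,v,\qquad\text{where } v\in\xi_i,\ u\in\eta_{i^*}.$$
Put $E(\xi,\eta)=\bigoplus_iE_i(\xi,\eta)$, and let
$$H=\bigcup_{\xi,\eta\in\calb}E(\xi,\eta)\subset E.$$
The spaces $E(\xi,\eta)$ form a vector subbundle of rank $r$ of $\calb^2\times E$, and $\calb^2$ is projective.
So $H$ is closed and irreducible, and $\dim H\leq 2\dim\calb+r=\dim G$.
Moreover, $H$ is invariant under left and right multiplication by $\rho(G)$.

In characteristic $0$, the following lemma is a form of Vinberg's description of the asymptotic semigroup \cite{Vinberg}. We give a direct proof.

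\begin{lem}\label{lem_cone}
One has $(G^d)_\infty=H^d$. In particular, $Z_\infty\subset H^d$ for all $Z$.
\end{lem}

\begin{proof}
It is enough to prove that $(G^d)_\infty\subset H^d$, because the first set is closed of dimension $N$ by Lemma \ref{lem_dim}, and the second one is irreducible of dimension at most $N$.
Projecting on each factor, we may assume that $d=1$.

Let $X\in G_\infty$, and put $\mathcal O=k[[z]]$ and $K=k((z))$.
The point $(X,0)$ lies in the closure of the image of the morphism $(g,t)\mapsto(t\cdot\rho(g),t)$, so it is the limit of this morphism along a curve.
Completing the curve at the relevant place, we get $g\in G(K)$ and $t\in K^*$ such that $(t\cdot\rho(g),t)$ has coordinates in $\mathcal O$ and reduces to $(X,0)$ modulo $z$.
Let $e>0$ be the valuation of $t$.

By the Cartan decomposition (\cite[4.4.3]{BT}), we can write $g=h_1\,\mu(z^{-1})\,h_2$, where $h_1,h_2\in G(\mathcal O)$ and $\mu$ is a dominant cocharacter of $T$.
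Since $H$ is bi-invariant, we may assume that $g=\mu(z^{-1})$.
Then $t^{n_i}\rho_i(g)$ acts on the weight space of weight $\lambda$ by a scalar of valuation $en_i-\langle\lambda,\mu\rangle$.
The smallest of these valuations is
$$c_i=en_i-\langle\omega_i,\mu\rangle,$$
so $c_i\geq 0$. By definition of $n_i$, we have $e\delta-\mu=\sum_jc_j\alpha_j^\vee$.

If $c_i>0$, then $X_i=0$.
If $c_i=0$, then
$$\langle\alpha_i,\mu\rangle=2e-\sum_{j\neq i}c_j\langle\alpha_i,\alpha_j^\vee\rangle\geq 2e>0 .$$
Therefore $\langle\lambda,\mu\rangle<\langle\omega_i,\mu\rangle$ for every weight $\lambda\neq\omega_i$ of $V_i$.
So $X_i$ is a multiple of the projection on $L_i$ along the other weight spaces, and this projection spans $E_i(B,\sigma_0B)$.
In both cases $X_i\in E_i(B,\sigma_0B)$, so $X\in H$.
\end{proof}

To parametrize $H^d$, we attach one flag to each letter. Let
$$\tilde H=\big\{(\xi,X)\in\calb^A\times E^d\ \big|\ X^j\in E(\xi^{x_j},\xi^{x_j^{-1}})\text{ for }j=1,\dots,d\big\},$$
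where $X=(X^1,\dots,X^d)$.
This is a direct sum of $dr$ line bundles over $\calb^A$, the component of $(\xi,X)$ in the summand $(j,i)$ being $X^j_i$.
Thus $\dim\tilde H=N$, and the projection $\tilde H\to H^d$ is proper and onto.

\subsection{Characters at infinity}

For $X\in E^d$, $a\in A$ and $i\in\Delta$, define $X^a_i\in\End(V_i)$ by
$$X_i^{x_j}=X^j_i\qquad\text{and}\qquad X_i^{x_j^{-1}}=(X^j_{i^*})^\dagger .$$
The word $w=a_1\cdots a_\ell$ defines polynomial functions on $E^d$ by
$$f_i(X)=\tr\big(X_i^{a_1}X_i^{a_2}\cdots X_i^{a_\ell}\big).$$
Using \eqref{eq_dagger} and $n_{i^*}=n_i$, we get
\begin{equation}\label{eq_homog}
f_i(t\cdot\rho(g))=t^{\ell n_i}\,\chi_i(w(g))\qquad\text{for all }g\in G^d,\ t\in k.
\end{equation}
We denote by
$$M=\{X\in H^d\mid f_1(X)=\dots=f_r(X)=0\}$$
the common zero set of these functions at infinity, and by $\tilde M$ its preimage in $\tilde H$. Note that $0\in M$.

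\begin{lem}\label{lem_product}
Let $(\xi,X)\in\tilde H$ and $i\in\Delta$. Then $f_i(X)=0$ if and only if one of the following holds:
\begin{enumerate}
\item $X_i^a=0$ for some letter $a$ occurring in $w$;
\item $(\xi^{a^{-1}},\xi^b)\in D_i$ for some turn $(a,b)$ of $w$.
\end{enumerate}
\end{lem}

\begin{proof}
Taking adjoints maps $E_{i^*}(\eta,\eta')$ to $E_i(\eta',\eta)$ for any two flags $\eta,\eta'$.
Hence $X^a_i\in E_i(\xi^a,\xi^{a^{-1}})$ for every letter $a$, positive or negative.
Write $X_i^a(y)=(u_a,y)\,v_a$ with $v_a\in\xi^a_i$ and $u_a\in\xi^{a^{-1}}_{i^*}$. Then
$$f_i(X)=\prod_{m\in\bbZ/\ell\bbZ}(u_{a_m},v_{a_{m+1}}).$$
If the first condition holds, this product vanishes.
Otherwise, all the vectors occurring in it are non-zero, and the factor of index $m$ vanishes exactly when $(\xi^{a_m^{-1}},\xi^{a_{m+1}})\in D_i$.
\end{proof}

\subsection{Coming back from infinity}

The set $M$ controls all the fibres of $\pi\circ w$ at once.

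\begin{prop}\label{prop_back}
\leavevmode
\begin{enumerate}
\item Every fibre of $\pi\circ w$ has dimension at most $\dim M$.
\item If $M$ has local dimension at most $N-r$ at one of its points, then $\pi\circ w$ is onto.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $\gamma=(\gamma_1,\dots,\gamma_r)\in\bbA^r$, and consider the closed set
$$P=\{(X,t)\in\widehat{G^d}\mid f_i(X)=\gamma_i\,t^{\ell n_i}\text{ for all }i\in\Delta\}.$$
By Lemma \ref{lem_cone}, $P\cap\{t=0\}=M\times\{0\}$.

Let $Z$ be an irreducible component of the fibre over $\gamma$.
By \eqref{eq_homog}, $\hat Z\subset P$, so $Z_\infty\subset M$.
The first assertion follows from Lemma \ref{lem_dim}.

Now let $X\in M$ be a point where $M$ has dimension at most $N-r$.
The set $P$ is cut out by $r$ equations in the irreducible variety $\widehat{G^d}$, which has dimension $N+1$.
So an irreducible component of $P$ through $(X,0)$ has dimension at least $N+1-r$, and cannot be contained in $M\times\{0\}$.
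Thus $P$ has a point with $t\neq0$.
Since $\rho(G)$ is closed in $E$, this point has the form $(t\cdot\rho(g),t)$ with $g\in G^d$.
By \eqref{eq_homog}, $\chi_i(w(g))=\gamma_i$ for all $i$.
\end{proof}

\section{Proof of Main Theorem and corollaries}\label{sec_proof}

\begin{prop}\label{prop_M}
One has $\dim M\leq N-r_0$.
\end{prop}

\begin{proof}
It is enough to prove the same bound for $\tilde M$.
Let $S\subset\Delta$ contain exactly one element of each orbit of the opposition involution, so that $\#S=r_0$.

Apply Lemma \ref{lem_product} to each $i\in S$.
We find that $\tilde M$ is covered by finitely many closed subsets $Q\subset\tilde H$ of the following kind.
There is a partition $S=S_1\sqcup S_2$, and $Q$ is defined by
\begin{itemize}
\item for each $i\in S_1$, one condition of the form $X^j_i=0$ or $X^j_{i^*}=0$;
\item for each $i\in S_2$, one condition of the form $(\xi^{b_i},\xi^{b_i'})\in D_i$, where $(b_i^{-1},b_i')$ is a turn of $w$.
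\end{itemize}
Since $w$ is cyclically reduced, $b_i\neq b'_i$.

The sets $\{i,i^*\}$, for $i\in S$, are pairwise disjoint.
Therefore the conditions of the first kind concern distinct summands of $\tilde H$, and they define a subbundle of corank $\#S_1$.
For the same reason, the Independence Lemma applies to the conditions of the second kind, and they define a subset $Y\subset\calb^A$ of codimension at least $\#S_2$.
The set $Q$ is the restriction of this subbundle to $Y$, so
$\dim Q\leq N-\#S_1-\#S_2=N-r_0$.
\end{proof}

\begin{proof}[Proof of Main Theorem]
By Propositions \ref{prop_back} and \ref{prop_M}, every fibre of $\pi\circ w$ has dimension at most $N-r_0$.

Assume that $-1\in W$, so that $r_0=r$.
Then $M$ is non-empty and has dimension at most $N-r$, so $\pi\circ w$ is onto by Proposition \ref{prop_back}.
Since $T/W$ has dimension $r$, every component of a fibre has codimension at most $r$, hence exactly $r$.
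Finally, for $G$ simply connected, $G^d$ and $T/W\simeq\bbA^r$ are smooth, and a morphism of smooth varieties whose fibres all have the expected dimension is flat (\cite[Theorem 23.1]{Matsumura}).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_fibres}]
We may assume that $g$ is a value of $w$.
The set $w^{-1}(g^G)$ is contained in a fibre of $\pi\circ w$.
It maps onto $g^G$, and all the fibres of this map are conjugate to $w^{-1}(g)$.
So $\dim w^{-1}(g)+\dim g^G\leq N-r_0$.

Assume that $-1\in W$.
If $g$ is regular, then $\dim g^G=\dim G-r$, so $w^{-1}(g)$ has codimension at least $\dim G$. The opposite inequality holds for any non-empty fibre.
It remains to see that the codimension $r$ is attained.
Torsion points are dense in $T$, so there is a regular element $s\in T$ of some finite order $m$.
For $w=x_1^m$, the fibre $w^{-1}(1)$ contains $s^G\times G^{d-1}$, which has codimension $r$.
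\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_rep}]
An epimorphism $F_d\to\Gamma$ has some $w\neq1$ in its kernel, and it identifies $\Hom(\Gamma,G)$ with a closed subset of $w^{-1}(1)$.
This gives the bound.
If $-1\in W$, equality holds for $\Gamma=\bbZ/m\bbZ*F_{d-1}$, with $m$ as above.

For the last assertion, let $Z$ be an irreducible component of codimension less than $r_0$.
Each set $Z\cap w^{-1}(1)$, for $w\neq1$, is a proper closed subset of $Z$.
An irreducible complex variety is not a countable union of proper closed subsets, so some point of $Z$ satisfies no relation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_compact}]
The group $G_c$ is the set of real points of a real form of its complexification $G$.
The real points of a variety of dimension $n$ have Hausdorff dimension at most $n$.
Since there are countably many words, the upper bound follows from Corollary \ref{cor_fibres}.
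For the lower bound, consider the tuples whose first entry is conjugate to a given regular element of finite order in $G_c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_girth}]
Fix a closed embedding of the group scheme $G$ into some $\SL_n$ over $\bbZ$.
Below, $C$ denotes various constants depending only on $G$, $d$ and this embedding.

Let $w\neq1$ have length at most $\ell$, and let $\zeta$ be a central element of $G(\bbF_q)$.
In the affine space of $d$-tuples of matrices, the variety $w^{-1}(\zeta)$ is defined by the equations of $G^d$, together with $n^2$ equations of degree at most $n\ell$.
By B\'ezout's inequality (\cite[Example 12.3.1]{Fulton}), the sum of the degrees of its irreducible components is at most $C\ell^{n^2}$.
An affine variety of dimension $e$, for which this sum is $D$, has at most $Dq^e$ points over $\bbF_q$ (\cite[Lemma 2.1]{CM}).
By Corollary \ref{cor_fibres}, $w^{-1}(\zeta)$ therefore has at most $C\ell^{n^2}q^{N-r_0}$ points over $\bbF_q$.

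Counting the points of the big cell gives $\#G(\bbF_q)\geq 2^{-r}q^{\dim G}$, and the centre of $G(\bbF_q)$ has bounded order.
So $w$ takes a central value with probability at most $C\ell^{n^2}q^{-r_0}$.
There are at most $C(2d-1)^\ell$ reduced words of length at most $\ell$.
Hence a relation of length at most $\ell$ holds in the quotient with probability at most
$C\ell^{n^2}(2d-1)^\ell q^{-r_0}$.
For $\ell\leq(r_0-\eps)\log_{2d-1}q$, this tends to $0$.
\end{proof}

\section{Words having an unmatched turn}\label{sec_onto}

We now prove Theorem \ref{thm_onto}. Its hypothesis says that $w$ has an unmatched turn in some basis.

\subsection{Surjectivity}

The second assertion of Proposition \ref{prop_back} only requires a bound on the dimension of $M$ at one point. An unmatched turn provides such a point.

\begin{prop}\label{prop_unmatched}
If $w$ has an unmatched turn, then $\pi\circ w$ is onto.
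\end{prop}

\begin{proof}
Let $(a,b)$ be an unmatched turn.
Choose $\xi\in\calb^A$ such that $\xi^{a^{-1}}=\xi^b$, and such that $(\xi^c,\xi^{c'})$ lies in no $D_i$ whenever $c\neq c'$ and $\{c,c'\}\neq\{a^{-1},b\}$.
This is possible because we only have to avoid finitely many proper closed subsets of the irreducible variety $\{\xi^{a^{-1}}=\xi^b\}$.
Choose a point $p=(\xi,X)\in\tilde H$ all of whose components $X^j_i$ are non-zero.
Since each $D_i$ contains the diagonal, $p\in\tilde M$ by Lemma \ref{lem_product}.

We describe $\tilde M$ near $p$, using Lemma \ref{lem_product} again.
On a neighbourhood of $p$, no $X_i^j$ vanishes, and a turn $(a',b')$ can make some $f_i$ vanish only if $\{a'^{-1},b'\}=\{a^{-1},b\}$.
This means that $(a',b')$ is $(a,b)$ or $(b^{-1},a^{-1})$, and the latter is not a turn.
So near $p$, the set $\tilde M$ is defined by the conditions
$$(\xi^{a^{-1}},\xi^b)\in D_i\quad\text{for all }i\in\Delta.$$
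The sets $\{(a^{-1},i^*),(b,i)\}$, for $i\in\Delta$, are pairwise disjoint because $a^{-1}\neq b$.
By the Independence Lemma with $S=\Delta$, the dimension of $\tilde M$ at $p$ is at most $N-r$.

Since no $X^j_i$ vanishes, $X$ determines all the lines $\xi^c_i$, hence all the flags $\xi^c$.
So $p$ is the only preimage of $X$ in $\tilde H$.
As $\tilde M\to M$ is proper and onto, $M$ is the union of the images of the irreducible components of $\tilde M$, and these images are closed.
Those which contain $X$ come from components containing $p$.
Thus the dimension of $M$ at $X$ is at most $N-r$, and Proposition \ref{prop_back} applies.
\end{proof}

\subsection{Generic words}

In a fixed basis, a long random word contains every turn, so we need to change the basis. Put $x=x_1$.

\begin{lem}\label{lem_basis}
Let $U$ be a reduced word in $x_2^{\pm1},\dots,x_d^{\pm1}$.
Assume that $xUx$ is a cyclic subword of $w$, and that $x^{-1}U^{-1}x^{-1}$ is not.
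Then $w$ has an unmatched turn in some basis.
\end{lem}

\begin{proof}
Write $w$ cyclically as $x^{\eps_1}u_1\cdots x^{\eps_n}u_n$, where $\eps_m=\pm1$, $u_m\in\langle x_2,\dots,x_d\rangle$, and $u_m\neq1$ whenever $\eps_m\neq\eps_{m+1}$.
Let $\phi$ be the automorphism which sends $x$ to $xU^{-1}$ and fixes the other generators.
Then $\phi(w)$ is conjugate to $x^{\eps_1}u'_1\cdots x^{\eps_n}u'_n$, where $u'_m$ is equal to
$$U^{-1}u_m,\qquad u_mU,\qquad U^{-1}u_mU,\qquad u_m$$
according to whether $(\eps_m,\eps_{m+1})$ is $(1,1)$, $(-1,-1)$, $(1,-1)$ or $(-1,1)$.
In the last two cases $u'_m\neq1$, so no letter $x^{\pm1}$ cancels.
By hypothesis, $u'_m=1$ for some $m$ in the first case, and for no $m$ in the second case.
So $(x,x)$ is a turn of the cyclic reduction of $\phi(w)$, and $(x^{-1},x^{-1})$ is not.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_onto}]
The first assertion follows from Proposition \ref{prop_unmatched} and Section \ref{sec_vocab}.

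For the second one, put $\nu=2d-1\geq5$ and $n=\lceil3\log_\nu L\rceil$, and assume that $L$ is large.
At least half of the reduced words of length $L$ are cyclically reduced. In particular there are at least $\nu^L/2$ cyclically reduced words.
Let $w$ be one of them, chosen uniformly. By Lemma \ref{lem_basis}, it is enough to show that each of the following properties has probability tending to $1$:
\begin{enumerate}
\item $w$ has a subword $xUx$, where $U$ has length $n$ and does not involve $x^{\pm1}$;
\item no two cyclic subwords of $w$ of length $n$ are inverse to each other.
\end{enumerate}

For the first property, we may work with a uniform reduced word, since passing to cyclically reduced words at most doubles the probability of failure.
Each letter after the first is then chosen uniformly among the $\nu$ allowed ones.
Cut the word into blocks of length $n+3$.
Conditionally on the preceding letters, a block has the form $cxUx$, with $c$ a letter and $U$ as required, with probability at least
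$$\frac{1}{2\nu^2}\Big(\frac{\nu-2}{\nu}\Big)^n\geq\frac1{2\nu^2}\Big(\frac35\Big)^{1+3\log_5L}\geq\frac{3}{10\nu^2}\,L^{-0.96}.$$
There are $\lfloor L/(n+3)\rfloor$ blocks, so the probability that none of them has this form tends to $0$.

For the second property, note that two cyclic subwords of length $n$ which are inverse to each other cannot overlap, since the overlap would be a non-empty reduced word equal to its own inverse.
There are at most $L^2$ pairs of disjoint cyclic intervals of length $n$.
If two given such intervals carry inverse words, then $w$ is determined by its restriction to the complement of the second one. This leaves at most $2\nu^{L-n}$ possibilities.
So the second property fails with probability at most $4L^2\nu^{-n}\leq4/L$.
\end{proof}

\section{Examples}\label{sec_examples}

We assume that $d\geq2$, and put $x=x_1$, $y=x_2$.

\paragraph{Words with large fibres.}
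Fibres of codimension $r$ are not special to proper powers.
Let $m$ be the order of a regular semisimple element $s$.
Every word $w$ in the normal closure of $x^m$ vanishes on $s^G\times G^{d-1}$.
This applies to $[x^m,y]$, and to non-trivial words lying arbitrarily deep in the derived series.
When $-1\in W$, Corollary \ref{cor_fibres} shows that $\dim w^{-1}(1)=N-r$ for all these words.

\paragraph{Unmatched turns in normal subgroups.}
Every non-trivial normal subgroup $R$ of $F_d$ contains words to which Theorem \ref{thm_onto} applies.
Indeed, a non-trivial element of $R$ has a conjugate whose reduced form is $x\cdots x^{-1}$, and another one whose reduced form is $x^{-1}\cdots x$.
Their product $u\in R$ begins and ends with the letter $x$.
The word
$$w=u\,y^n\,u\,y^n\,u\,y^{-2n}$$
belongs to $R$. For $n$ large, it satisfies the hypothesis of Lemma \ref{lem_basis} with $U=y^{-2n}$.

\paragraph{Where the method stops.}
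Let $w$ be a cyclically reduced word in which every reduced pair of letters occurs as a turn.
One has $(\xi,\eta)\in D_i$ if and only if $(\eta,\xi)\in D_{i^*}$.
So by Lemma \ref{lem_product}, the functions $f_i$ and $f_{i^*}$ have the same zeros on $H^d$.
Thus $M$ is defined in $H^d$ by $r_0$ equations, and $\dim M=N-r_0$.
Proposition \ref{prop_M} is therefore optimal in every type.
This does not show that $\pi\circ w$ has a fibre of codimension $r_0$.
It shows that, to reach the bound $r$ when $-1\notin W$, one needs more information than the leading terms $f_i$ in a given basis.

\end{document}
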